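\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{remark}[prop]{Remark}

\newcommand{\cvb}{\overline{cv}_n}
\newcommand{\CVb}{\overline{CV}_n}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title{Asymptotically Periodic Dynamics of Endomorphisms of $F_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the forward orbits of an arbitrary injective endomorphism $\phi$ of $F_n$ in the closure of Outer space. There is an integer $q$ such that, for every very small tree $T$, the trees $T\phi^{qk}$ either converge projectively or become trivial after a number of steps that does not depend on $T$. For automorphisms $q$ depends only on $n$, which answers a question of Levitt and Lustig. For irreducible non-surjective $\phi$ we remove the admissibility hypothesis from Reynolds' theorem on sink dynamics, and we show that the convergence is uniformly exponential. In particular, a power of $\phi$ maps Outer space into a compact subset of itself, although $\phi$ need not; this settles a problem of Mutanguha.
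\end{abstract}

\section{Introduction}

Throughout, $F=F_n$ is a free group of rank $n\ge 2$, $cv_n$ is unprojectivized Outer space, $\cvb$ is the space of very small $F$-trees, and $CV_n\subseteq\CVb$ are their projectivizations. An injective endomorphism $\phi$ sends a tree $T$ to the tree $T\phi$ with length function $l_T\circ\phi$. If $\phi$ is not surjective, then $T\phi$ can be trivial, and we then write $T\phi=0$. One calls $\phi$ \emph{admissible} if this happens for no $T\in\cvb$, and \emph{irreducible} if no positive power of $\phi$ maps a non-trivial proper free factor into a conjugate of itself.

Levitt and Lustig \cite{LL03}, building on \cite{BFH97}, proved that irreducible automorphisms act on $\CVb$ with north-south dynamics. Reynolds \cite{Rey10} proved that an admissible irreducible non-surjective endomorphism has sink dynamics: all of $\CVb$ converges uniformly to one point $[T_\phi]\in CV_n$. Mutanguha \cite{Mut20} reproved the convergence inside $CV_n$, where admissibility plays no role, and asked whether the image of $CV_n$ is always bounded \cite[Problem 1.1]{Mut20}.

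Less is known in the reducible case, even for automorphisms. Convergence has been studied for Dehn twists \cite{CL95} and for unipotent polynomially growing automorphisms \cite{BFH05, LY17}. The growth of conjugacy classes, and the limit trees to which exponential growth gives rise, are also well understood \cite{Lev09, Mut22, CHHL}. The difficulty lies with the trees in the boundary that do not detect the attracting laminations. In the introduction to \cite{LL08}, Levitt and Lustig ask whether there is a single $q$ such that $[T]\phi^{qk}$ converges for all $\phi\in Out(F_n)$ and all boundary points $[T]$, as is the case for mapping classes. Our main result (Theorem \ref{T.Main} and Corollary \ref{C.Uniform}) gives a positive answer, and it drops both of Reynolds' hypotheses.

\begin{theorem}\label{T.Intro1}
Let $\phi:F_n\to F_n$ be an injective endomorphism. There is $q\ge1$ such that for every $T\in\cvb$, either $T\phi^k=0$ for some $k$, or there are $\lambda>0$, an integer $d\ge0$ and $T_\infty\in\cvb$ with
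$$\lim_{k\to\infty}\frac{1}{k^d\lambda^k}\,T\phi^{qk}=T_\infty\qquad\text{and}\qquad T_\infty\phi^q=\lambda T_\infty .$$
If $\phi$ is an automorphism, then $q$ can be chosen to depend only on $n$.
\end{theorem}

For non-surjective $\phi$ our $q$ depends on $\phi$; we do not obtain a bound in terms of $n$. The first alternative is controlled by the next result (Theorem \ref{T.Survive} and Corollary \ref{C.Survive}), which says that admissibility always holds eventually.

\begin{theorem}\label{T.Intro2}
Let $\phi:F_n\to F_n$ be an injective endomorphism. There is $m$ such that $\phi$ is defined everywhere on the closure in $\CVb$ of $\{[T\phi^m] : T\in\cvb,\ T\phi^m\ne0\}$, and maps this compact set to itself. In particular, if $T\phi^k=0$ for some $k$, then $T\phi^m=0$.
\end{theorem}

Together these give the following form of sink dynamics, proved in Section \ref{S.Irred}. Reynolds' theorem is the case where $T\phi^m\ne0$ for all $T$.

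\begin{theorem}\label{T.Intro3}
Let $\phi:F_n\to F_n$ be irreducible and non-surjective, with stable tree $T_\phi\in cv_n$ and expansion factor $\lambda$. There are $m$, $C$ and $\rho<1$ with the following property. For every $T\in\cvb$ with $T\phi^m\neq0$ there is $c(T)>0$ such that
$$\left|\frac{l_T(\phi^k(g))}{c(T)\,\lambda^k\, l_{T_\phi}(g)}-1\right|\le C\rho^k\qquad\text{for all }k\ge m\text{ and }g\ne1 .$$
In particular, $[T\phi^k]\to[T_\phi]$ uniformly over all such $T$, and $CV_n\phi^k$ is relatively compact in $CV_n$ for large $k$.
\end{theorem}

Example \ref{E.Unbounded} shows that one cannot always take $k=1$ in the last statement.

The main new point concerns trees with $T\phi^k\to0$. After passing to an invariant subgroup, we show that any two such trees with trivial arc stabilizers have a common refinement. They therefore form a polyhedral cone, on which $\phi$ acts linearly. Several ingredients are borrowed. The first step of Lemma \ref{L.Overlap} follows Reynolds' treatment of free factors in \cite{Rey11}. The count of double cosets in Proposition \ref{P.Transverse} comes from Mutanguha's study of iterated pullbacks \cite{Mut21}. Proposition \ref{P.Compatible} adapts Kropholler's corner argument \cite{Kro90}. The use of train track splittings to compute growth is standard; see \cite{Lev09, CHHL}.

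\subsection{Organization}
Section \ref{S.Back} states the results that we use about trees and free groups. Section \ref{S.Trivial} proves Theorem \ref{T.Intro2}, and Section \ref{S.Contract} treats trees with $T\phi^k\to0$. In Section \ref{S.Models} we combine the train track maps of Feighn and Handel with the relative immersions of Mutanguha to encode $\phi$ by a substitution. In Section \ref{S.Growth} we use this substitution to find the asymptotics of $l_T(\phi^k(g))$. Theorem \ref{T.Intro1} is proved in Section \ref{S.Dynamics}, and Theorem \ref{T.Intro3} in Section \ref{S.Irred}.

\section{Background}\label{S.Back}

This section fixes notation and collects known results. By an \emph{arc} we always mean a non-degenerate compact arc.

\subsection{Length Functions}
A minimal action of $F$ on an $\mathbb R$-tree $T$ is \emph{very small} if arc stabilizers are trivial or maximal cyclic and tripod stabilizers are trivial. We identify such a tree with its translation length function $l_T$, so sums, multiples and limits of trees are taken in $\mathbb R^F$. The set $\cvb\cup\{0\}$ is the closure of $cv_n$, and $\CVb$ is compact \cite{CL95, BF94}. We write $\overline T$ for the metric completion of $T$, and $T_H$ for the minimal subtree of a non-elliptic finitely generated subgroup $H$.

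Given a basis $(h_i)$ of $H$, put $\|T\|_H=\max_{i,j}\{l_T(h_i),l_T(h_ih_j)\}$, and put $\|T\|=\|T\|_F$. Some point of $T$, which can be taken in $T_H$ when $H$ is not elliptic, is moved at most $2\|T\|_H$ by every $h_i$. Hence $l_T(h)\le C_h\|T\|_H$ for $h\in H$, and a change of basis alters $\|T\|_H$ by a bounded factor. If $T\in cv_n$, we also get $\vol(T_H/H)\le C\|T\|_H$.

\subsection{Very Small Trees}

\begin{prop}\label{P.BBT}\cite{BFH97, LL03}
Let $T\in\cvb$, let $G$ be a simplicial tree with a free cocompact action of $F$, and let $\eta:G\to T$ be equivariant and linear on edges.
\begin{enumerate}
\item[(i)] There is a constant $BBT(\eta)$ such that $\eta([x,y])$ always lies in the $BBT(\eta)$-neighborhood of $[\eta(x),\eta(y)]$. For the Cayley tree of a basis $(a_i)$, with $\eta(1)=p$, one can take $BBT(\eta)=\sum d(p,a_ip)$.
\item[(ii)] If $T$ has dense orbits, then its arc stabilizers are trivial, and for each $p\in T$ there are bases for which $\sum d(p,a_ip)$ is arbitrarily small.
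\item[(iii)] Let $T$ have dense orbits, and let $X\in\partial F$ be represented by a ray with bounded image. There is a point $Q(X)\in\overline T$, independent of $\eta$, such that a tail of the ray is mapped within $2BBT(\eta)$ of $Q(X)$.
\end{enumerate}
\end{prop}

Statement (iii) also holds for a free splitting $T$, and there one can achieve $BBT(\eta)=0$ by blowing up the vertices.

\begin{prop}\label{P.Rank}\cite{GL95}
A tree $T\in\cvb$ has finitely many conjugacy classes of point stabilizers. They have rank at most $n$, and at most $n-1$ if $T$ has trivial arc stabilizers.
\end{prop}

By a \emph{one-edge splitting} we mean a minimal simplicial tree with one orbit of edges, of length one, whose stabilizers are trivial or maximal cyclic.

\begin{prop}\label{P.Levitt}\cite{Lev94}
Every $T\in\cvb$ splits canonically as a graph of actions, with edges of positive length and with vertex actions that have dense orbits (possibly on a point). Consequently $T=T_0+\sum a_iT_i$, where $T_0$ is trivial or has dense orbits, the $T_i$ are finitely many one-edge splittings, and $a_i>0$.
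\end{prop}

We call $\sum a_iT_i$ the \emph{simplicial part} of $T$. A \emph{transverse covering} of a tree is an invariant family of closed subtrees, no two sharing an arc, such that every arc is covered by finitely many of them. The next statement combines geometric approximation \cite{GL95} with \cite[Proposition 1.25]{Gui08}.

\begin{prop}\label{P.Geometric}
Let $T\in\cvb$, $x\in T$, and let $\Sigma\subseteq F$ be finite. There are an $F$-tree $T'$, an equivariant map $T'\to T$ that is piecewise isometric on arcs, and a preimage $x'$ of $x$, such that the map is isometric on the convex hull of $\Sigma x'$. Moreover, $T'$ has a transverse covering each of whose members is an arc or is indecomposable. In an indecomposable member, any arc is covered by finitely many translates of any other.
\end{prop}

A non-atomic invariant length measure $\mu$ on $T$ defines a tree $T_\mu$, the metric quotient of $T$ for the pseudometric $\mu([x,y])$. Its length function is linear in $\mu$. If $T$ has trivial arc stabilizers, then so does $T_\mu$. Every image of $T$ under an equivariant $1$-Lipschitz alignment-preserving map is of the form $T_\mu$ with $\mu\le\mu_L$, the Lebesgue measure.

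\begin{prop}\label{P.Measures}\cite[Corollary 5.4]{Gui00}
If $T\in\cvb$ has dense orbits, then the cone $M_0(T)$ of non-atomic invariant length measures is generated by at most $3n-4$ elements.
\end{prop}

A \emph{direction} in $T$ is a component of the complement of a point.

\begin{prop}\label{P.Core}\cite[Theorem 6.1]{Gui05}, \cite[Section A.3]{GL17}
For $T,T'\in\cvb$, one of the following holds.
\begin{enumerate}
\item[(i)] The trees are \emph{compatible}: $l_T+l_{T'}$ is the length function of a tree that maps onto $T$ and $T'$ by equivariant alignment-preserving maps, and whose metric is the sum of the two pulled-back pseudometrics.
\item[(ii)] There are arcs $I\subseteq T$ and $I'\subseteq T'$ such that every product of directions that meets $I\times I'$ meets every $F$-orbit in $T\times T'$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{L.Arcs}
Let $T$ have trivial arc stabilizers.
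\begin{enumerate}
\item[(i)] If two non-commuting elements each move $x,x'\in\overline T$ by at most $\epsilon$, then $d(x,x')\le10\epsilon$.
\item[(ii)] For any arcs $I,J$, only finitely many $g\in F$ satisfy $gJ\subseteq I$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) fails, both elements act on the middle part of $[x,x']$ by translations of size at most $\epsilon$, so their commutator fixes an arc. If (ii) fails, choose distinct $g_i$ for which the endpoints of $g_iJ\subseteq I$ converge. For large $i\ne j$, the elements $g_jg_i^{-1}$ are hyperbolic with arbitrarily small translation length. By (i) they lie in one cyclic group, which is impossible.
\end{proof}

\subsection{Subgroups of Free Groups}

\begin{prop}\label{P.Subgroups}
Let $H\le F$ be non-trivial and finitely generated.
\begin{enumerate}
\item[(i)] (M.~Hall; see \cite{KM02}) $H$ is a free factor of a subgroup of finite index.
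\item[(ii)] (Takahasi; see \cite{KM02}) There are finitely many subgroups containing $H$ such that every subgroup containing $H$ has one of them as a free factor.
\item[(iii)] \cite{Neu90} If $H$ has rank $r$, then $H\cap gHg^{-1}$ is non-cyclic for at most $2(r-1)^2$ double cosets $HgH$.
\item[(iv)] \cite{Swa77} Suppose that $\emptyset\ne W\subsetneq F$, that $WH=W$, and that $Wa\setminus W$ is finite for all $a\in F$. Then $H$ lies in a proper free factor.
\end{enumerate}
\end{prop}

\section{Trees That Become Trivial}\label{S.Trivial}

In this section we prove Theorem \ref{T.Intro2}. From now on $\phi$ is an injective endomorphism of $F$, and $H_k=\phi^k(F)$. We choose bases so that $\|T\|_{H_k}=\|T\phi^k\|$.

\begin{defn}
An \emph{envelope} is a subgroup of least possible rank among the subgroups that contain some $H_k$. We call $\phi$ \emph{tight} if $F$ is an envelope.
\end{defn}

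No $H_k$ lies in a proper free factor of an envelope. If $V\supseteq H_m$ is an envelope and $m\ge1$, then $\phi^m|_V$ is a tight endomorphism of $V$. Automorphisms are tight.

\begin{lemma}\label{L.Volume}
Let $V\le F$ be finitely generated, let $V=P\ast_{\langle a\rangle}$ be an HNN decomposition with $a\ne1$, and let $T\in cv_n$. Then $l_T(a)\le\vol(T_P/P)$.
\end{lemma}

\begin{proof}
For a vertex or edge $\sigma$ of the Bass--Serre tree, let $V_\sigma$ be its stabilizer. For $t\in T_V$, the cells $\sigma$ with $t\in T_{V_\sigma}$ form a subgraph. It is finite, because $V_\sigma$ acts cocompactly on $T_{V_\sigma}$ and $V$ acts freely on $T$. A finite forest has no more edges than vertices. Integrated over $T_V/V$, the number of edges gives $l_T(a)$ and the number of vertices gives $\vol(T_P/P)$.
\end{proof}

\begin{theorem}\label{T.Survive}
There are $m$ and constants $C_k$ such that $\|T\phi^m\|\le C_k\|T\phi^k\|$ for all $k$ and all $T\in\cvb$.
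\end{theorem}

\begin{proof}
By continuity it suffices to consider $T\in cv_n$. Call $g\in F$ \emph{short} if for each $k$ the ratio $l_T(g)/\|T\|_{H_k}$ is bounded on $cv_n$. It is enough to check this for large $k$. Let $r$ be the rank of the envelopes. Choose an envelope $V\supseteq H_m$ for which the short elements of $V$ span a subspace of $H_1(V;\mathbb Q)$ of largest possible dimension. It suffices to show that $\|T\|_V/\|T\|_{H_k}$ is bounded for each $k\ge m$.

If it is not, then a limit of rescaled restrictions to $V$ is a non-trivial very small $V$-tree in which $H_k$ and all short elements of $V$ are elliptic. This tree does not have dense orbits, by Proposition \ref{P.Rank} and the minimality of $r$. Proposition \ref{P.Levitt} then gives a one-edge splitting of $V$ in which the same elements are elliptic.

Let $P\supseteq H_k$ be a vertex group; it has rank at least $r$. The edge group $\langle a\rangle$ is non-trivial, since $P$ is not a proper free factor. If the splitting were an amalgam, the Euler characteristic would force the other vertex group to be cyclic, hence equal to $\langle a\rangle$, contradicting minimality. So $V=P\ast_{\langle a\rangle}$, with the stable letter conjugating $a$ to some $a'\in P$, and $P$ has rank $r$. Thus $P$ is an envelope.

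For $j\ge k$ the map $T_{H_j}/H_j\to T_P/P$ is onto, since $H_j$ lies in no proper free factor of $P$. By Lemma \ref{L.Volume},
$$l_T(a)\le \vol(T_P/P)\le\vol(T_{H_j}/H_j)\le C\|T\|_{H_j},$$
so $a$ and $a'$ are short. We have $H_1(V;\mathbb Q)=\big(H_1(P;\mathbb Q)/\langle a-a'\rangle\big)\oplus\mathbb Q$, and equality of ranks gives $a-a'\ne0$. Every short element of $V$ is conjugate into $P$. Hence the span of the short elements of $P$ maps onto that of $V$ with non-zero kernel. This contradicts the choice of $V$.
\end{proof}

\begin{cor}\label{C.Survive}
Let $\mathcal X\subseteq\CVb$ be the closure of $\{[T\phi^m]:T\phi^m\ne0\}$. Then $Y\phi^j\ne0$ for all $[Y]\in\mathcal X$ and all $j$, and $\mathcal X\phi\subseteq\mathcal X$.
\end{cor}

\begin{proof}
The inequality $\|Y\|\le C_{m+j}\|Y\phi^j\|$ passes to the closure. So $\phi$ is defined and continuous on $\mathcal X$, and it preserves the dense subset defining $\mathcal X$.
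\end{proof}

\section{Contracted Trees}\label{S.Contract}

Let $\D=\D(\phi)$ consist of $0$ and the trees $T\in\cvb$ that have trivial arc stabilizers and satisfy $T\phi^k\to0$. The goal of this section is to show that $\D$ is a polyhedral cone when $\phi$ is tight.

\subsection{Transverse Coverings}

\begin{lemma}\label{L.Cover}
Let $T\in\cvb$ have trivial arc stabilizers, and let $H$ be a finitely generated subgroup contained in no subgroup of rank less than $n$. Then $H$ is not elliptic, and there is a finite subtree $K\subseteq T_H$ such that every arc of $T$ is covered by finitely many translates of $K$.
\end{lemma}

\begin{proof}
Proposition \ref{P.Rank} shows that $H$ is not elliptic. Let $\Sigma$ consist of $1$ and a basis of $H$, take $x\in T_H$, and apply Proposition \ref{P.Geometric}. Let $K$ and $K'$ be the convex hulls of $\Sigma x$ and $\Sigma x'$. The tree $T'$ has trivial arc stabilizers, and its minimal subtree maps onto $T$. So it suffices to cover each arc $I$ of that minimal subtree by finitely many translates of $K'$. We may assume that $I$ lies in one member $Y$ of the transverse covering.

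Suppose that $I$ cannot be so covered. If $Y$ is indecomposable, then no translate of $K'$ shares an arc with $Y$. If $Y$ is an arc, then its stabilizer is trivial, so only finitely many translates of $K'$ share an arc with it. In both cases some arc $J\subseteq I$ shares an arc with no translate of $K'$.

Let $\mu$ be the restriction of Lebesgue measure to $F\cdot J$. Then $T'_\mu$ is a non-trivial $F$-tree with trivial arc stabilizers. Since $\mu(K')=0$, the group $H$ is elliptic in it. This contradicts Proposition \ref{P.Rank}.
\end{proof}

\begin{lemma}\label{L.Overlap}
Let $T$ have trivial arc stabilizers, and let $H$ be a finitely generated non-elliptic subgroup acting on $T_H$ with dense orbits. If $T_H$ and $gT_H$ share an arc, then $H\cap gHg^{-1}$ is non-cyclic.
\end{lemma}

\begin{proof}
Let $F'$ be a subgroup of finite index having $H$ as a free factor. We first show that $T_H$ and $fT_H$ share no arc if $f\in F'\setminus H$. Suppose they share $[p,p']$. The subgroups $H$ and $fHf^{-1}$ generate their free product. By Proposition \ref{P.BBT}, suitable bases of the two factors give a map from a Cayley tree of the product to $T$, with $1\mapsto p$ and with arbitrarily small $BBT$. Choose $h\in H$ and $h'\in fHf^{-1}$ with $hp$ and $h'p$ close to $p'$. The geodesic from $h$ to $h'$ passes through $1$, so $p$ is close to $[hp,h'p]$, a contradiction.

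Hence any arc lies in $LT_H$ for at most $[F:F']$ cosets $L\in F/H$. Choose an arc $I\subseteq T_H\cap gT_H$ for which the set $\mathcal L$ of these cosets is as large as possible. Let $\Sigma$ be the set of $h\in H$ such that $hI$ and $I$ share an arc. By maximality $\Sigma$ preserves $\mathcal L$. So a subgroup of finite index in $\langle\Sigma\rangle$ lies in $H\cap gHg^{-1}$, and it suffices to show that $\langle\Sigma\rangle$ is non-cyclic.

A cyclic group contains only finitely many elements of $\Sigma$. This is clear for a hyperbolic generator, and for an elliptic one it follows from the triviality of arc stabilizers. On the other hand, take $p\in T_H$ and a basis $(h_i)$ of $H$ with $\sum d(p,h_ip)<\epsilon$. Finitely many $H$-translates of the segments $[p,h_ip]$ cover $I$. Comparing lengths, some subarc of some $[p,h_ip]$ lies in $hI$ for at least $|I|/\epsilon$ elements $h\in H$. Thus $\Sigma$ is infinite.
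\end{proof}

\begin{prop}\label{P.Transverse}
Let $\phi$ be tight, and let $T\in\cvb$ be such that $T\phi^k$ has dense orbits for every $k\ge0$. Then for each $k$ the subtrees $LT_{H_k}$, $L\in F/H_k$, are distinct and form a transverse covering of $T$.
\end{prop}

\begin{proof}
Write $T_k=T_{H_k}$. By Lemma \ref{L.Cover}, every arc is covered by finitely many translates of a compact subset of $T_k$. It remains to show that $T_k$ and $gT_k$ share no arc when $g\notin H_k$; it then follows that $T_k$ is closed. If $g\in H_j\setminus H_{j+1}$, we may replace $T$ by $T\phi^j$. So we may assume that $g\notin H_1$ and that $T_1$ and $gT_1$ share an arc.

Fix $N$, and let $1\le m\le N$. Lemma \ref{L.Cover}, applied to $H_m\le H_1$, gives $g_m\in H_1gH_1$ such that $T_m$ and $g_mT_m$ share an arc. By Lemma \ref{L.Overlap}, $H_m\cap g_mH_mg_m^{-1}$ is non-cyclic. So $H_N$ has non-cyclic intersection with its conjugate by $\phi^{N-m}(g_m)$. This element lies in $H_{N-m}\setminus H_{N-m+1}$, so we have found $N$ distinct double cosets of $H_N$. For $N>2(n-1)^2$ this contradicts Proposition \ref{P.Subgroups}(iii).
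\end{proof}

Suppose that $\phi$ is tight and $0\ne T\in\D$. Then every $T\phi^k$ is non-trivial, by Proposition \ref{P.Rank}, and it has dense orbits. Indeed, a simplicial part would give a free splitting $Y$ with $Y\phi^j\to0$. Since $l_Y$ takes integer values, some $H_j$ would be elliptic in $Y$, contradicting tightness. So Proposition \ref{P.Transverse} applies to $T$.

\subsection{Compatibility}
For an oriented arc $J=[x,y]$, let $\hat U(J)$ be the direction at $x$ that contains $y$. Let $U(J)\subseteq\hat U(J)$ be the set of points whose projection to $J$ is $y$.

\begin{prop}\label{P.Compatible}
If $\phi$ is tight, then any two non-trivial trees $T,T'\in\D$ are compatible.
\end{prop}

\begin{proof}
Suppose not, and let $I,I'$ be as in Proposition \ref{P.Core}(ii). Let $\epsilon$ be less than one sixth of the length of each. Choose $k$ large, and put $H=H_k$, $Y=T_H$ and $Y'=T'_H$. Then a Cayley tree of $H$ maps to both $Y$ and $Y'$ with $BBT<\epsilon$. Let $y\in Y$ and $y'\in Y'$ be the images of $1$.

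We first find cosets $L,L'\in F/H$, possibly equal, and oriented arcs $J\subseteq LY$ and $J'\subseteq L'Y'$ in the interiors of $I$ and $I'$, such that
\begin{equation}\label{E.Corner}
(fy,fy')\notin\hat U(J)\times\hat U(J')\qquad\text{for all }f\in L\cup L'.
\end{equation}

Suppose that $LY$ shares an arc with $I$ and $L'Y'$ shares an arc with $I'$, for some $L\ne L'$. By Proposition \ref{P.Transverse}, $L'Y$ projects to a single point of the first arc. Choose $J$ in that arc, pointing away from this point, so that $L'Y$ misses $\hat U(J)$. Likewise choose $J'$ so that $LY'$ misses $\hat U(J')$. Then \eqref{E.Corner} holds.

Otherwise $I\subseteq LY$ and $I'\subseteq LY'$ for a single coset $L$, and by translating we may assume $L=H$. Let $U_1,U_2$ be the directions at the endpoints of the middle third of $I$ that contain the outer thirds. Define $U_1',U_2'$ similarly. Suppose that each $U_i\times U_j'$ contains a point $(h_{ij}y,h_{ij}y')$ with $h_{ij}\in H$. Bounded backtracking in $T$ shows that the geodesics $[h_{11},h_{12}]$ and $[h_{21},h_{22}]$ of the Cayley tree are disjoint. Bounded backtracking in $T'$ shows that $[h_{11},h_{21}]$ and $[h_{12},h_{22}]$ are disjoint. This cannot happen in a tree. So one of the four products contains no such point, and it provides $J$ and $J'$.

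Now put
$$W=\{f\in F: fy\in U(J)\text{ and } fy'\in U(J')\}.$$
This set is non-empty by the choice of $I$ and $I'$, and it misses $L\cup L'$. For $f\notin L\cup L'$, the tree $fY$ projects to one point of $J$ and $fY'$ projects to one point of $J'$. Hence $WH=W$.

Fix $a\in F$. We claim that only finitely many $f\in W$ have $fa\notin W$. By symmetry it suffices to count those with $fay\notin U(J)$. For such $f$ the segment $[y,ay]$ shares an arc with $f^{-1}LY$, which leaves finitely many possibilities for $f^{-1}L$. Writing $L=uH$, we see that $f$ lies in one of finitely many sets $uHu^{-1}f_0$.

Let $f=ef_0\in W$ with $e\in uHu^{-1}$. Since $eu\in L$, condition \eqref{E.Corner} gives $J\subseteq e[uy,f_0y]$ or $J'\subseteq e[uy',f_0y']$. By Lemma \ref{L.Arcs}(ii) there are finitely many such $e$, which proves the claim. Proposition \ref{P.Subgroups}(iv) now puts $H$ in a proper free factor, contradicting tightness.
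\end{proof}

\begin{prop}\label{P.Cone}
If $\phi$ is tight, then $\D$ is a convex cone generated by at most $3n-4$ elements.
\end{prop}

\begin{proof}
The common refinement of two trees in $\D$ has trivial arc stabilizers, so $\D$ is closed under sums. Any finitely many elements of $\D$ are of the form $T_\mu$, where $T$ is their sum. By Proposition \ref{P.Measures}, $\D$ spans a vector space of finite dimension. We may assume $\D\ne\{0\}$. Let $T^*$ be the sum of a basis of this space contained in $\D$.

For $T\in\D$ and small $\epsilon>0$ we have $T^*-\epsilon T\in\D$. Hence $T=T^*_\mu$ for some $\mu\le\mu_L/\epsilon$. Conversely, $T^*_\mu\in\D$ whenever $\mu$ is bounded by a multiple of $\mu_L$. These measures form a face of $M_0(T^*)$, and $\D$ is a linear image of that face.
\end{proof}

\subsection{Rates of Decay}

\begin{cor}\label{C.Decay}
For any injective $\phi$ there is $q$ with the following property. If $T\in\D$ and no $T\phi^k$ is trivial, then $k^{-d}\lambda^{-k}T\phi^{qk}$ converges to a non-trivial tree, for some $d\ge0$ and $0<\lambda<1$. In particular, $\|T\phi^k\|$ decays exponentially for every $T\in\D$.
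\end{cor}

\begin{proof}
Let $V\supseteq H_m$ be an envelope, and put $\psi=\phi^m|_V$. Then $\psi$ acts on the generators of $\D(\psi)$ by a non-negative matrix $N$. By Perron--Frobenius theory there is $p$ such that each entry of $N^{pk}$ is eventually zero or asymptotic to some $ck^d\lambda^k$. Keeping the dominant terms, we find that $k^{-d}\lambda^{-k}T_V\psi^{pk}$ converges to a non-zero $Y\in\D(\psi)$. Necessarily $\lambda<1$.

Now $l_T(\phi^{mp(k+1)}(g))=l_T(\psi^{pk}(\phi^{mp}(g)))$ for $g\in F$. The group $\phi^{mp}(F)$ contains $\psi^p(V)$, so it is not elliptic in $Y$. We may therefore take $q=mp$.
\end{proof}

The next lemma will exclude unbounded sublinear growth.

\begin{lemma}\label{L.Drift}
Let $T\in\cvb$ have trivial arc stabilizers, and let $g\in F$. Suppose that points $p_k\in\overline T$ satisfy $p_{k+1}=\phi^k(g)p_k$ and $d(p_k,p_{k+1})\to0$. Then $(p_k)$ is bounded.
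\end{lemma}

\begin{proof}
Put $H=\{h\in F: d(p_k,\phi^k(h)p_k)\to0\}$. This is a subgroup, it contains $g$, and $\phi(H)\le H$. We first show that it has rank at most $n$.

If not, let $K$ be a free factor of $H$ of rank $n+1$. By Proposition \ref{P.Subgroups}(ii), there is a minimal subgroup $V\supseteq K$ of rank at most $n$. It is not contained in $H$, since otherwise $K$ would be a free factor of $V$. So for some $v\in V$, the distance $d(p_k,\phi^k(v)p_k)$ is bounded away from $0$ along a subsequence.

Put $N_k=\|T\phi^k\|_V$, and choose $x_k\in T$ moved at most $2N_k$ by the $\phi^k$-images of a basis of $V$. Lemma \ref{L.Arcs}(i), applied to two non-commuting elements of $\phi^k(K)$, gives $d(x_k,p_k)=O(N_k)+o(1)$. Hence $N_k$ is bounded away from $0$ along the subsequence. A limit of the restrictions of $T\phi^k/N_k$ to $V$ is then a non-trivial very small $V$-tree in which $K$ is elliptic. By Proposition \ref{P.Rank}, this contradicts the minimality of $V$.

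If $H$ is cyclic, then $\phi$ raises its generator to a non-zero power, so $H$ is elliptic and $p_k\in Hp_0$ is bounded. Otherwise Corollary \ref{C.Decay} applies to $\phi|_H$. It gives $\theta<1$ and $x_k\in T$ with $d(x_k,\phi^k(h)x_k)=O(\theta^k)$ for each $h\in H$. Lemma \ref{L.Arcs}(i), applied to two non-commuting elements of $\phi^{k+1}(H)$, gives $d(x_k,x_{k+1})=O(\theta^k)$. So $x_k$ converges to some $x\in\overline T$ with $d(x,\phi^k(g)x)=O(\theta^k)$. Finally,
$$d(x,p_k)\le d(x,p_0)+\sum_{j<k}d(x,\phi^j(g)x),$$
which is bounded.
\end{proof}

\section{Substitution Models}\label{S.Models}

We now show that the iterates of a conjugacy class are eventually produced by a substitution without cancellation.

\begin{defn}
A \emph{model} for $\phi$ consists of a simplicial tree $G$ and a graph $\Gamma$, both with free cocompact $F$-actions, an equivariant map $\pi:\Gamma\to G$, and a $\phi$-equivariant map $s:\Gamma\to\Gamma$. Both maps take vertices to vertices and edges to non-trivial edge paths. An edge path $w$ in $\Gamma$ is \emph{legal} if $\pi s^k(w)$, without tightening, is a geodesic for all $k\ge0$. We require:
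\begin{enumerate}
\item[(M1)] every edge is legal;
\item[(M2)] for each $g\ne1$, some $\phi^k(g)$ preserves a legal line.
\end{enumerate}
\end{defn}

The tree $G$ need not be minimal, and $\Gamma$ need not be connected. Replacing $s$ by $s^q$ gives a model for $\phi^q$.

\begin{remark}\label{R.Provisional}
Our constructions first produce a graph with finitely many orbits of vertices and of \emph{permanent} edges, but infinitely many orbits of \emph{provisional} edges. Each provisional edge is mapped by $s$ either to a provisional edge or to a path of permanent edges, and the second case occurs after finitely many steps. The smallest $s$-invariant subgraph containing the vertices and the permanent edges is then cocompact. Every edge is eventually mapped into it, so we may pass to this subgraph.
\end{remark}

\subsection{Automorphisms}
We use the following results of Feighn and Handel \cite[Sections 3 and 4]{FH11}. Every outer automorphism has a power, with exponent depending only on the rank, that is \emph{forward rotationless}. Such a power is represented by a \emph{CT} $f:\Delta\to\Delta$. Let $f_\#$ denote $f$ followed by tightening.

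A path or circuit is \emph{completely split} if it is a concatenation of \emph{terms} between which there is no cancellation under any $f^k_\#$. The terms are the edges of irreducible strata, the indivisible Nielsen paths, the exceptional paths, and the taken connecting paths. Their endpoints are vertices. The $f_\#$-image of a term is completely split. Every circuit, and every non-trivial path between vertices, is completely split after enough iterations. All but finitely many terms have the form $E_iw^p\bar E_j$, where $w$ is a cyclically reduced closed Nielsen path, and $E_i,E_j$ are edges with $f(E_i)=E_iw^{d_i}$ and $f(E_j)=E_jw^{d_j}$.

\begin{lemma}\label{L.Pointed}
Let $\theta$ be an automorphism of a finitely generated free group $A$. Let $X$ be a free $A$-set with finitely many orbits, and let $\sigma:X\to X$ be a $\theta$-equivariant bijection. Assume that $X\neq\emptyset$ or that $A$ is non-cyclic. Then some $\theta^q$ has a model such that:
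\begin{enumerate}
\item[(i)] $X$ is a set of vertices of $\Gamma$, on which $\pi$ is injective and $s=\sigma^q$;
\item[(ii)] for distinct $x,y\in X$ there is $k$ such that a legal path joins $s^k(x)$ to $s^k(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
After passing to a power, there are orbit representatives $x_i$ with $\sigma(x_i)=u_ix_i$ and $u_i\in A$. Let $A'$ be the free product of $A$ with groups $B_i$ that are free of rank two. Extend $\theta$ to $A'$ by letting it act on $B_i$ as conjugation by $u_i$. Pass to a further power that is represented by a CT $f:\Delta\to\Delta$, and let $\tilde f$ be the $\theta$-equivariant lift.

The lift $u_i^{-1}\tilde f$ commutes with $B_i$, so it has a fixed point \cite[Section 2]{BH92}. This point and a $B_i$-translate of it bound a lift of a Nielsen path, so there is a fixed vertex $y_i$. Translating by $B_i$, we can put the $y_i$ in distinct $A$-orbits. We identify $ax_i$ with $ay_i$ for $a\in A$; then $\tilde f=\sigma$ on $X$.

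We first build a model over $A'$ with tree $\tilde\Delta$. Start with the vertices of $\tilde\Delta$, on which $s=\tilde f$, and one edge for each lift of each term. For each unordered pair $E_i,E_j$ as above, possibly equal, add a new copy of the lifts of the base point of $w$. Add edges $\mathsf a$, $\mathsf w$, $\mathsf b$ over the lifts of $E_i$, $w$, $E_j$, using the new vertices at that base point. On a new vertex, let $s$ be $\tilde f$ followed by sliding along $w^{-d_j}$. We can then put
$$s(\mathsf a)=\mathsf a\,\mathsf w^{d_i-d_j},\qquad s(\mathsf w)=\mathsf w,\qquad s(\mathsf b)=\mathsf b .$$

When $p(d_i-d_j)\ge0$, delete the edges for the term $E_iw^p\bar E_j$, and represent that term by the legal path $\mathsf a\,\mathsf w^p\,\bar{\mathsf b}$. The remaining terms of this form give provisional edges, because $f_\#$ adds $d_i-d_j$ to $p$. On the edge of a term, define $s$ using the complete splitting of its $f_\#$-image. Completely split paths and circuits are now represented by legal paths and lines, so Remark \ref{R.Provisional} gives a model over $A'$ satisfying (i) and (ii).

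Finally, let $G$ be the convex hull of $X$ in $\tilde\Delta$, or all of $\tilde\Delta$ if $X=\emptyset$. Let $\Gamma$ be the union of $X$, the legal paths between points of $X$, and the legal lines preserved by non-trivial elements of $A$. This graph is invariant under $A$ and $s$. It is $A$-cocompact, because it maps into the $A$-cocompact tree $G$.
\end{proof}

\subsection{Non-surjective Endomorphisms}

\begin{prop}\label{P.Immersion}\cite{Mut21}
Let $\phi$ be injective and not surjective. There are a cocompact simplicial $F$-tree $S$ with trivial edge stabilizers, and an injective $\phi$-equivariant map $f:S\to S$ taking vertices to vertices. Moreover, there is a free factor system $\mathcal A$, elliptic in $S$, whose conjugacy classes are permuted by $\phi$, and some power of $\phi$ maps every vertex stabilizer into a conjugate of a member of $\mathcal A$.
\end{prop}

If $f(v)=v$, then $\phi$ restricts to an automorphism of the stabilizer $A_v$. Indeed, if $A_v\neq1$, then $\phi^k(A_v)\le A\le A_v$ for some $k\ge1$ and some conjugate $A$ of a member of $\mathcal A$. Then $\phi^k(A)=A$, and injectivity gives $A_v=A$.

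\begin{prop}\label{P.Model}
Some power of every injective endomorphism has a model.
\end{prop}

\begin{proof}
Automorphisms are covered by Lemma \ref{L.Pointed} with $X=\emptyset$. Otherwise take $S$ and $f$ as above. Call a vertex $v$ \emph{fixed} if $f(v)=g_vv$ for some $g_v\in F$. After passing to a power, $f$ maps every vertex to a fixed one. Let $X_v$ be the set of oriented edges with origin $v$, and let $Df$ send an edge to the first edge of its image.

For fixed $v$, the map $g_v^{-1}Df$ is an injection of $X_v$ that is equivariant for an automorphism of $A_v$. There are finitely many orbits, so it is a bijection. After passing to a common power, Lemma \ref{L.Pointed} provides models $(G_v,\Gamma_v)$ for the fixed vertices. For any other vertex, let $G_v$ be a free cocompact $A_v$-tree containing $X_v$ as a set of vertices, and let $\Gamma_v=X_v$. We make these choices equivariantly.

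Let $G$ be obtained from $S$ by replacing each $v$ with $G_v$ and attaching each $e\in X_v$ at the corresponding vertex. Let $\Gamma$ consist of the graphs $\Gamma_v$, the edges of $S$, and one provisional \emph{turn edge} for each pair of distinct points of each $X_v$. The map $\pi$ sends a turn edge to the geodesic between its endpoints.

On $\Gamma_v$, define $s$ by the model for $v$, translated by $g_v$, if $v$ is fixed, and by $Df$ otherwise. Send an edge $e$ of $S$ to the path $f(e)$ with turn edges inserted. Send the turn edge from $x$ to $y$ to a legal path in $\Gamma_{f(v)}$ from $s(x)$ to $s(y)$ if there is one, and to the turn edge from $s(x)$ to $s(y)$ if there is not. By Lemma \ref{L.Pointed}(ii), Remark \ref{R.Provisional} applies.

Consider a path that follows a geodesic of $S$, with consecutive edges joined by turn edges or by legal paths in the graphs $\Gamma_v$. Its $\pi$-image is a geodesic. Since $f$ is injective, its $s$-image is a path of the same kind, so it is legal. This gives (M1), and it gives (M2) for elements that are hyperbolic in $S$. If $g$ is elliptic, then $\phi(g)$ stabilizes a fixed vertex, and (M2) comes from the model at that vertex.
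\end{proof}

\section{Growth of Legal Paths}\label{S.Growth}

The purpose of this section is to prove the following.

\begin{prop}\label{P.Growth}
There is $q$ with the following property. Let $T$ be a one-edge splitting, or a tree in $\cvb$ with dense orbits. Then for each $g\in F$ the sequence $l_T(\phi^{qk}(g))$ either converges, or is asymptotic to $ck^d\lambda^k$ with $c>0$ and $k^d\lambda^k\to\infty$. For given $T$, only finitely many pairs $(d,\lambda)$ occur.
\end{prop}

We replace $\phi$ by a power that has a model. A \emph{letter} is an orbit of oriented edges of $\Gamma$. Thus $s$ acts on words as a substitution, and $M$ denotes its transition matrix. A letter $b$ is \emph{growing} if the length of $s^k(b)$ is unbounded. After passing to a further power, we may assume:
\begin{enumerate}
\item[(N1)] $s$ induces an idempotent map on the orbits of vertices.
\item[(N2)] $M$ is block triangular, each diagonal block is positive or zero, and $1$ is the only root of unity that can be an eigenvalue of $M$.
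\item[(N3)] If $b$ is not growing, then the word $s^k(b)$ is independent of $k\ge1$. If $b$ is growing, then $s^k(b)$ converges to a right-infinite word.
\end{enumerate}
For the last assertion, arrange that the map sending $b$ to the first growing letter of $s(b)$ is idempotent. If $b$ is fixed by this map, then $s(b)=ub\cdots$ with no growing letter in $u$. The words $s^k(b)$ are nested if $u$ is empty, and otherwise they converge to $s(u)s(u)\cdots$. The other growing letters are handled by applying $s$ once. All three properties persist under taking powers.

Fix $T$ and an equivariant map $\eta:G\to T$. For a geodesic $\gamma$ in $G$, let $|\gamma|$ be the distance between the images of its endpoints. For a legal path $w$, put $d_k(w)=|\pi s^k(w)|$. Bounded backtracking gives
\begin{equation}\label{E.Add}
d_k(b_1\cdots b_m)=d_k(b_1)+\dots+d_k(b_m)+O(m).
\end{equation}
If $w$ is a fundamental domain for $g$ on a legal line, it also gives $l_T(\phi^k(g))=d_k(w)+O(1)$. Call a letter $b$ \emph{bounded} if $d_k(b)$ is bounded. The substance of Proposition \ref{P.Growth} is in the next lemma.

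\begin{lemma}\label{L.Bounded}
After passing to a power that does not depend on $T$, the following hold.
\begin{enumerate}
\item[(i)] If $g$ preserves a legal line all of whose letters are bounded, then $l_T(\phi^k(g))$ converges.
\item[(ii)] If $s(b)=ubv$, where all letters of $u$ and $v$ are bounded, then $d_k(b)$ is bounded or asymptotic to $ck$ with $c>0$.
\end{enumerate}
\end{lemma}

\subsection{Trivial Arc Stabilizers}\label{SS.Lines}
Here $T$ has dense orbits or is a free splitting. For an oriented line $\ell$ in $G$ with bounded image in $T$, put $\delta_T(\ell)=d(Q(\ell^-),Q(\ell^+))$.

Let $w$ be a finite legal path, and put $\gamma_k=\pi s^k(w)$. Call a letter $b$ \emph{recurrent} if it occurs in $s(b)$. By (N2), repeatedly expanding the non-recurrent letters writes $s^k(w)$, for large $k$, as a concatenation of \emph{blocks} $s^{k-j}(b)$. Here $(b,j)$ runs through a fixed finite list, and each $b$ is recurrent. For each growing recurrent $b$, fix an occurrence of $b$ in $s(b)$. Iterating gives a \emph{central copy} of $b$ in $s^k(b)$, around which the words $s^k(b)$ are nested.

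Mark on $\gamma_k$ the endpoints of all blocks and the initial vertices of the central copies. The distance between consecutive marks is eventually constant or tends to infinity. Group the marks into clusters of bounded diameter, and discard the clusters at the two ends of $\gamma_k$. Choose one mark in each remaining cluster, and call these the \emph{centers} $c_{1,k},\dots,c_{m,k}$.

By (N1) we can write $c_{i,k}=g_{i,k}c_i$ for large $k$, where
\begin{equation}\label{E.Center}
g_{i,k+1}=\phi(g_{i,k})u_i
\end{equation}
for some fixed $u_i\in F$. By (N3) and nestedness, $g_{i,k}^{-1}\gamma_k$ converges to a line $\ell_i$. These lines do not depend on $T$.

\begin{lemma}\label{L.Lines}
Suppose that all letters of $w$ are bounded. Then the lines $\ell_i$ have bounded image in $T$, and the points $p_{i,k}=g_{i,k}Q(\ell_i^-)$ satisfy
$$\lim_k d(p_{i,k},p_{j,k})=\delta_T(\ell_i)+\dots+\delta_T(\ell_{j-1})\qquad(i<j).$$
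\end{lemma}

\begin{proof}
Each segment of $\ell_i$ is a translate of a segment of some $\gamma_k$, so the image of $\ell_i$ is bounded.

Up to pieces of bounded length, the segment between two consecutive centers joins a central copy to an endpoint of its block. That whole block lies in the line of the center near the central copy. The line of the other center contains a part of the segment whose length tends to infinity. So we can choose points $x_{0,k},\dots,x_{m,k}$ on $\gamma_k$, alternating with the centers and at distance tending to infinity from them, and numbers $R_k\to\infty$, such that $g_{i,k}\ell_i$ contains the $R_k$-neighborhood of $[x_{i-1,k},x_{i,k}]$ in $\gamma_k$.

Given $\epsilon>0$, take a free cocompact simplicial tree $G'$ and a map $\eta':G'\to T$ with $BBT(\eta')\le\epsilon$. Fix an equivariant map $G\to G'$, which is a quasi-isometry. Let $x'_{i,k}$ be the projection of the image of $x_{i,k}$ to the tightened image of $\gamma_k$. For large $k$ these points occur in order. By bounded cancellation, $x'_{i-1,k}$ and $x'_{i,k}$ also lie on the tightened image of $g_{i,k}\ell_i$, far out toward its two ends.

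By Proposition \ref{P.BBT}(iii), their $\eta'$-images are within $2\epsilon$ of $g_{i,k}Q(\ell_i^-)$ and $g_{i,k}Q(\ell_i^+)$ respectively. Distances between consecutive images add up with an error of at most $2\epsilon$ per point. So the formula holds up to $O(m\epsilon)$, and $\epsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L.Bounded} in this case]
(i) If no letter is growing, then the conjugacy class of $\phi^k(g)$ is eventually constant. Otherwise apply Lemma \ref{L.Lines} to several consecutive fundamental domains, choosing the centers periodically. Let $\ell_1,\dots,\ell_r$ be the lines of one period, and let $\delta=\sum\delta_T(\ell_i)$. We get points $p_k$ with $d(p_k,\phi^k(g)p_k)\to\delta$ and $d(p_k,\phi^k(g)^2p_k)\to2\delta$. Since $l_T(h)=\max\{0,d(p,h^2p)-d(p,hp)\}$ for all $h$ and $p$, we obtain
\begin{equation}\label{E.Sum}
\lim_k l_T(\phi^k(g))=\delta_T(\ell_1)+\dots+\delta_T(\ell_r).
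\end{equation}

(ii) Composing $\phi$ with an inner automorphism, and $s$ with the corresponding translation, we may assume that $s(b)=ubv$ holds for an actual edge $b$. Then
$$s^k(b)=s^{k-1}(u)\cdots s(u)\,u\,b\,v\,s(v)\cdots s^{k-1}(v).$$
By symmetry it suffices to treat the right half, and we may assume that $v$ is non-empty. Let $z_k$ be the initial vertex of $s^k(v)$. By (N1), $z_2=gz_1$ for some $g\in F$, so $z_{k+1}=\phi^{k-1}(g)z_k$ for $k\ge1$. If $v$ has no growing letter, then $z_k=g^{k-1}z_1$ and the claim is clear.

Otherwise apply Lemma \ref{L.Lines} to the paths $v\,s(v)\cdots s^{N+1}(v)$, choosing the points $\pi(z_k)$ as centers. We get points $p_k\in\overline T$, at constant distance from $\eta\pi(z_k)$, with $p_{k+1}=\phi^{k-1}(g)p_k$. Moreover, there is $\delta\geq0$ such that $d(p_k,p_{k+N})\to N\delta$ for every $N$. If $\delta=0$, then $(p_k)$ is bounded by Lemma \ref{L.Drift}. If $\delta>0$, cut the path into groups of $N$ steps. Bounded backtracking gives $d(p_1,p_k)=\delta k+O(k/N)+o(k)$ for every $N$, so $d(p_1,p_k)\sim\delta k$.
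\end{proof}

\subsection{Cyclic Edge Stabilizers}

\begin{proof}[Proof of Lemma \ref{L.Bounded} in the remaining case]
Let $T$ be a one-edge splitting, and let $\varepsilon$ be an oriented edge with maximal cyclic stabilizer $E$. Choose $\eta$ to take vertices to vertices. The edges of $G$ whose images cross $\varepsilon$ lie in an $E$-cocompact subtree $\Omega$. Call the translates $g\Omega$, indexed by $F/E$, \emph{walls}. Say that a geodesic \emph{crosses} $g\Omega$ if $g\varepsilon$ separates the images of its endpoints. Then $|\gamma|$ is the number of walls crossed by $\gamma$. If $\gamma_1\gamma_2$ is a geodesic, then
$$|\gamma_1\gamma_2|=|\gamma_1|+|\gamma_2|-2\kappa,$$
where $\kappa$ is the number of walls crossed by both. Each such wall contains the common endpoint.

A \emph{state} is an orbit of pairs consisting of a vertex and a wall containing it. There are finitely many states. The \emph{type} of a geodesic $\gamma$ records one datum for each wall $g\Omega$ through its initial vertex. If $\gamma$ stays in the wall, it records the state at the terminal vertex. If not, it records the side of $g\varepsilon$ to which the terminal vertex is mapped. A geodesic that has left a wall neither returns nor changes sides. So the types of $\gamma_1$ and $\gamma_2$ determine the type of $\gamma_1\gamma_2$. Also, the types of $\bar\gamma_1$ and $\gamma_2$ determine $\kappa$.

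Since $E$ is malnormal, a ray lies in at most one wall. Let $b$ be growing, so that $\pi s^k(b)$ converges, up to translation, to a ray. The datum for a wall not containing this ray is eventually constant. For a wall containing it there are, for large $k$, at most three possible values: either side, or the one state whose wall contains the limit ray of $\bar b$.

Let $B$ be the number of letters. The family of types of the paths $\pi s^k(b)$ thus eventually takes at most $3^B$ values, and it determines the family for $k+1$. After we replace $s$ by its $(3^B)!$-th power, these types are eventually constant. Then, for every legal path $w$, the error term in \eqref{E.Add} is eventually constant.

In (ii) it follows that $d_{k+1}(b)-d_k(b)$ is eventually constant, as soon as we know that $d_k$ is eventually constant on bounded letters. The same fact gives (i), because $l_T(\phi^k(g))=\max\{0,d_k(ww')-d_k(w)\}$ for consecutive fundamental domains $w,w'$.

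To prove this fact, note that $s$ preserves the set of bounded letters. Let $M'$ be the corresponding submatrix of $M$, and let $\mathbf d_k$ be the vector of values of $d_k$ on these letters. For large $k$, $\mathbf d_{k+1}-M'\mathbf d_k$ is constant. A bounded integer solution of such a recursion is eventually periodic. The differences $\mathbf d_{k+1}-\mathbf d_k$ are eventually periodic under $M'$, so by (N2) they are eventually constant, and hence zero.
\end{proof}

\subsection{Unbounded Letters}

\begin{proof}[Proof of Proposition \ref{P.Growth}]
We show that each letter is bounded or satisfies $d_k(b)\sim ck^d\lambda^k$ with $c>0$. By (M2), \eqref{E.Add} and Lemma \ref{L.Bounded}(i), this suffices. We argue by induction on the diagonal blocks of $M$.

Let $N$ be such a block, and let $\mathbf x_k$ be the vector of values of $d_k$ on its letters. By \eqref{E.Add}, $\mathbf x_{k+1}=N\mathbf x_k+\mathbf y_k$. By induction, either $\mathbf y_k$ is bounded, or $k^{-d}\lambda^{-k}\mathbf y_k\to\mathbf y$, where $k^d\lambda^k\to\infty$ and $\mathbf y$ is non-negative and non-zero. The case $N=0$ is immediate. If $N=(1)$, we sum the $\mathbf y_k$ when they are unbounded, and we use Lemma \ref{L.Bounded}(ii) when they are bounded.

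Otherwise $N$ is positive, with Perron--Frobenius eigenvalue $\mu>1$ and spectral projection $\Pi$. We may assume that $\mathbf x_k$ is unbounded. If $\mathbf u$ is a positive left eigenvector, then $\mathbf u\mathbf x_{k+1}\ge\mu\,\mathbf u\mathbf x_k-C$, so $\liminf\mu^{-k}\mathbf u\mathbf x_k>0$. Now use $\mathbf x_k=N^k\mathbf x_0+\sum_{j<k}N^{k-1-j}\mathbf y_j$.
\begin{itemize}
\item If $\mathbf y_k$ is bounded or $\lambda<\mu$, then $\mu^{-k}\mathbf x_k$ converges to a multiple of the positive eigenvector, and this multiple is non-zero.
\item If $\lambda=\mu$, then $k^{-d-1}\mu^{-k}\mathbf x_k\to\Pi\mathbf y/((d+1)\mu)$.
\item If $\lambda>\mu$, then $k^{-d}\lambda^{-k}\mathbf x_k\to(\lambda-N)^{-1}\mathbf y$.
\end{itemize}
In each case all entries of the limit are positive.
\end{proof}

\section{Dynamics on $\CVb$}\label{S.Dynamics}

We can now prove Theorem \ref{T.Intro1}, beginning with the convergence.

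\begin{theorem}\label{T.Main}
For every injective endomorphism $\phi$ there is $q$ such that, for each $T\in\cvb$, either $T\phi^k=0$ for some $k$, or $k^{-d}\lambda^{-k}T\phi^{qk}$ converges to some $T_\infty\in\cvb$, for suitable $d\ge0$ and $\lambda>0$. In the second case $T_\infty\phi^q=\lambda T_\infty$.
\end{theorem}

\begin{proof}
Let $q$ be a common multiple of the integers in Proposition \ref{P.Growth} and Corollary \ref{C.Decay}. For length functions, the stated alternative is preserved by positive linear combinations: keep the dominant terms. Non-zero limits of very small trees are very small. By Proposition \ref{P.Levitt}, we may therefore assume that $T$ is a one-edge splitting or has dense orbits.

If some sequence $l_T(\phi^{qk}(g))$ is unbounded, normalize by the fastest growth rate that occurs. Proposition \ref{P.Growth} then gives a non-zero limit. Otherwise $T\phi^{qk}$ converges, and we are done unless the limit is $0$. In that case $T\phi^k\to0$. A one-edge splitting then becomes trivial, because its lengths are integers. A tree with dense orbits is handled by Corollary \ref{C.Decay}. The last assertion follows on replacing $k$ by $k+1$.
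\end{proof}

It remains to bound the periods of automorphisms. We need two more known results.

First, let $\phi$ be forward rotationless \cite[Section 3]{FH11}. Then every $\phi$-periodic conjugacy class is fixed. Suppose also that the endpoints of a line $\ell$ are non-repelling fixed points of an automorphism in the outer class of a positive power of $\phi$. Then either $\ell$ is birecurrent, or $\phi(\ell)$ is a translate of $\ell$. Indeed, unless $\ell$ is an axis or a generic leaf of an attracting lamination, the automorphism is principal, and the claim is part of the definition of rotationless.

Second, Guerch \cite{Gue} proved that the kernel $IA_n(3)$ of $Out(F_n)\to GL_n(\mathbb Z/3)$ has unique roots: two of its elements with equal $k$-th powers, $k\ge1$, are equal.

\begin{prop}\label{P.Period}
There is $q_n$ such that, for every automorphism $\alpha$ of $F_n$, each $\alpha$-periodic point of $\CVb$ is fixed by $\alpha^{q_n}$.
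\end{prop}

\begin{proof}
Choose $q_n$, divisible by $(3n-4)!$, so that $\phi=\alpha^{q_n}$ is always forward rotationless and in $IA_n(3)$. Suppose that $T\phi^p=\lambda T$.

Assume first that $\lambda\ne1$. Automorphisms preserve the covolume of the simplicial part, so $T$ has dense orbits. Replacing $\alpha$ by its inverse if necessary, we have $T\in\D(\alpha)$. The automorphism $\alpha$ permutes the extreme rays of this cone, and by Proposition \ref{P.Cone} there are at most $3n-4$ of them. So $T$ is a sum of eigenvectors of $\phi$ with positive eigenvalues. The periodic sequence $[T\phi^k]$ therefore converges, and so it is constant.

Now let $\lambda=1$. Each summand in Proposition \ref{P.Levitt} is periodic, so we may treat the summands separately.

Suppose that $T$ has dense orbits or is a free splitting. We must show that $l_T(\phi(g))=l_T(g)$, and we may assume that the class of $g$ is not periodic. Take a model satisfying (N1)--(N3) for $\phi^q$, where $p$ divides $q$. Formula \eqref{E.Sum} applies to both $T$ and $T\phi$, with the same lines, and gives
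$$l_T(g)=\sum\delta_T(\ell_i),\qquad l_T(\phi(g))=\sum\delta_T(\phi(\ell_i)).$$
By \eqref{E.Center}, $\ell_i=\lim\Psi_i^k(\gamma)$, where $\Psi_i$ is in the outer class of $\phi^q$ and $\gamma$ is the axis of a non-periodic class. Each endpoint of $\ell_i$ is the limit of a non-constant forward orbit, so it is a non-repelling fixed point of $\Psi_i$. Hence $\phi(\ell_i)$ is a translate of $\ell_i$, or both lines are birecurrent.

A birecurrent line with bounded image has $\delta_T=0$. Otherwise, for a map whose $BBT$ is much smaller than $\delta_T$, some segment of the line would have image of length close to $\delta_T$, and its infinitely many repetitions would make the image unbounded. So the two sums agree term by term.

Finally, let $T$ be a one-edge splitting over $\langle a\rangle\ne1$, with Dehn twist $\tau$. A power of $\phi^p$ commutes with $\tau$ in $Out(F_n)$. So $\phi$ and $\tau\phi\tau^{-1}$ are elements of $IA_n(3)$ with a common power, and they are equal. For every $Y\in cv_n$ we have $[Y\tau^k]\to[T]$ \cite{CL95}. Letting $k\to\infty$ in $Y\tau^k\phi=Y\phi\tau^k$ gives $[T\phi]=[T]$, and then $T\phi=T$ by periodicity.
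\end{proof}

\begin{cor}\label{C.Uniform}
For automorphisms, Theorem \ref{T.Main} holds with $q=q_n$.
\end{cor}

\begin{proof}
Put $\phi=\alpha^{q_n}$, and let $k^{-d}\lambda^{-k}T\phi^{qk}\to T_\infty$ as in Theorem \ref{T.Main}. By Proposition \ref{P.Period}, $T_\infty\phi=\lambda^{1/q}T_\infty$. Applying $\phi^r$ for $0\le r<q$, we find that $j^{-d}\lambda^{-j/q}T\phi^j\to q^{-d}T_\infty$.
\end{proof}

\section{Irreducible Endomorphisms}\label{S.Irred}

In this section $\phi$ is irreducible and not surjective. By \cite{Rey10, Mut20}, it is represented by an expanding immersion $f$ of a marked graph, with primitive transition matrix and connected Whitehead graphs. The stable tree $T_\phi$ is the universal cover with the Perron--Frobenius metric, and $T_\phi\phi=\lambda T_\phi$ with $\lambda>1$. In particular, $\bigcap H_k=1$.

We use one more result of \cite{Mut20}. If $\phi'$ is in the outer class of a positive power of $\phi$, and $P$ is a non-trivial finitely generated subgroup with $\phi'(P)\le P$, then $P$ contains a subgroup of finite index in some $\phi'^k(F)$.

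\begin{lemma}\label{L.Dies}
If $T\in\cvb$ and $\|T\phi^k\|$ is bounded, then $T\phi^k=0$ for some $k$.
\end{lemma}

\begin{proof}
Otherwise Theorem \ref{T.Main} gives $Y\in\cvb$ with $Y\phi^q=\theta Y$ and $0<\theta\le1$.

The map $\phi^q$ sends each point stabilizer of $Y$ into a point stabilizer, and these fall into finitely many conjugacy classes. If $Y$ were not free, some non-trivial stabilizer would be mapped into a conjugate of itself by a power of $\phi$. By the result just quoted, some $H_k$ would then be elliptic, which is false. So $Y$ is free.

The simplicial part of $Y$ is therefore a free splitting. Its non-trivial vertex groups act with dense orbits, so $\phi^q$ maps each of them into a vertex group. By irreducibility, either $Y\in cv_n$ or $Y$ has dense orbits. The first case is impossible, because $\theta\le1$ and $\phi$ expands every conjugacy class.

Choose an envelope $V\supseteq H_m$, with $m\geq1$ divisible by $q$, and put $\psi=\phi^m|_V$. The group $\psi^k(V)$ contains $H_{m(k+1)}$, which acts with dense orbits on its minimal subtree and lies in no proper free factor of $\psi^k(V)$. So $Y_V\psi^k$ has no simplicial part. By Proposition \ref{P.Transverse}, the translates of $Y_{\psi(V)}$ form a transverse covering of $Y_V$, and the stabilizer of $Y_{\psi(V)}$ is $\psi(V)$.

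Since the action is free, the skeleton of this covering \cite[Lemma 1.5]{Gui08} has trivial edge stabilizers. So $\psi(V)$ is a free factor of $V$. The ranks are equal, so $\psi(V)=V$, which contradicts $\bigcap H_k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.Intro3}]
Given $T\in\cvb$, choose an equivariant map $T_\phi\to T$ for which the images of edges have length $O(\|T\|)$, and whose $BBT$ is $O(\|T\|)$. Here and below the implied constants depend only on $\phi$. For each edge $e$ of the marked graph, let $\mathbf d_k(e)$ be the distance in $T$ between the images of the endpoints of a lift of $f^k(e)$.

Let $M$ be the transition matrix, and let $\mathbf v$ be the vector of edge lengths of $T_\phi$, so that $M\mathbf v=\lambda\mathbf v$. Since $f$ is an immersion, $\mathbf d_{k+1}=M\mathbf d_k+O(\|T\|)$. Choose $\rho<1$ such that $\rho\lambda$ exceeds $1$ and the moduli of the other eigenvalues of $M$. Then
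$$\lambda^{-k}\mathbf d_k=c(T)\mathbf v+O(\rho^k\|T\|)$$
for some $c(T)\ge0$. Summing along the immersed loop that represents $g$ gives
\begin{equation}\label{E.Rate}
\big|\lambda^{-k}l_T(\phi^k(g))-c(T)\,l_{T_\phi}(g)\big|\le C\rho^k\,\|T\|\,l_{T_\phi}(g).
\end{equation}
In particular, $c$ is continuous and homogeneous, and $c(T\phi)=\lambda c(T)$.

If $\mathbf u$ is a positive left eigenvector of $M$, the recursion also gives $\mathbf u\mathbf d_k=\lambda^kc(T)\,\mathbf u\mathbf v+O(\|T\|)$. So $c(T)=0$ implies that $\|T\phi^k\|$ is bounded, and then some $T\phi^k$ is trivial by Lemma \ref{L.Dies}. Hence $c(Y)/\|Y\|$ is positive on the compact set $\mathcal X$ of Corollary \ref{C.Survive}, and it has a positive lower bound there. Applying \eqref{E.Rate} to $Y=T\phi^m$ and dividing by $c(Y)\,l_{T_\phi}(g)$ gives the stated estimate.

The estimate puts $[T\phi^k]$ in any prescribed neighborhood of $[T_\phi]$ for large $k$, independently of $T$. Since $CV_n$ is open in $\CVb$, the last assertion follows.
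\end{proof}

We close with two examples in $F_2=\langle a,b\rangle$. Both are immersions of the rose with primitive transition matrix and with Whitehead graph a $4$-cycle. By \cite{Mut20}, both are irreducible and non-surjective.

\begin{example}
Let $\phi(a)=ab$ and $\phi(b)=ba$. The image $\langle ab,\ a^{-1}(ab)a\rangle$ is the vertex group of an HNN splitting over $\langle ab\rangle$. So $\phi$ is not admissible, and it is covered by Theorem \ref{T.Intro3} but not by the theorem of \cite{Rey10}.
\end{example}

\begin{example}\label{E.Unbounded}
Let $\phi(a)=b$ and $\phi(b)=a^2ba$. Let $Y$ be the HNN splitting with vertex group $\langle b,a^{-1}ba\rangle$ and stable letter $a$. Then $b$ fixes an edge on the axis of $a^2ba$, so $Y\phi$ is non-trivial and has an edge with non-trivial stabilizer. Approximating $Y$ from $cv_2$ shows that $CV_2\phi$ accumulates at $[Y\phi]$. A finite union of simplices of $CV_2$ accumulates only at trees with trivial edge stabilizers. Hence $CV_2\phi$ meets infinitely many simplices, and the passage to a power in Theorem \ref{T.Intro3} is necessary.
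\end{example}

\end{document}
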